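# Homotopy and homeomorphism types in families of real quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basu and Kettner bounded the number of stable homotopy types in a $k$-parameter family of closed sets defined by $m$ quadratic inequalities in $\mathbb R^\ell$ by $(2^m\ell kd)^{O(mk)}$, where $d$ is the degree in the parameters. For $m\le \ell$ we bound the number of ordinary homotopy types by $6d^k(33\ell/m)^{(m+1)k}$. We also treat sets that are not closed, and we find the exact order of growth in the homogeneous case. In contrast, we construct a one-parameter family of intersections of three quadrics with $2^{2^{\Omega(\ell)}}$ homeomorphism types. This disproves a conjecture of Basu and Vorobjov. It also shows that semi-algebraic sets do not in general have triangulations of singly exponential size.

## 1. Introduction

Let $\ell,m,k,d\ge1$, and let
$$\mathcal P=\{P_1,\dots,P_m\}\subset\mathbb R[Y_1,\dots,Y_\ell,X_1,\dots,X_k],\qquad \deg_YP_i\le2,\quad \deg_XP_i\le d.$$
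A *$\mathcal P$-set* $S\subset\mathbb R^{\ell+k}$ is defined by a Boolean formula in the signs of the $P_i$. It is *$\mathcal P$-closed* if the formula has no negations and its atoms are $P_i\ge0$ or $P_i\le0$. We study the fibres $S_x$, $x\in\mathbb R^k$. We call this the *affine case*. In the *spherical case*, the $P_i$ are quadratic forms in $n$ variables $Y$, and $S\subset\mathbb S^{n-1}\times\mathbb R^k$.

### Previous results

Kettner's thesis [K, Theorem 4.1] and Basu–Kettner [BK] prove that the fibres of a $\mathcal P$-closed set have at most
$$(2^m\ell kd)^{O(mk)}\tag{1}$$
*stable* homotopy types. They obtain ordinary homotopy types in the special case of a disjunction of homogeneous inequalities. The general theorem of Basu and Vorobjov [BV] counts ordinary homotopy types, but its bound $(2^\ell mkd)^{O(k\ell)}$ is exponential in $\ell$. Lerario [L] and Basu–Rizzie [BR] later sharpened the Betti number bounds for quadrics. To my knowledge, (1) has not been improved.

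For homeomorphism types of fibres of semi-algebraic maps, cylindrical decomposition gives a doubly exponential bound. A singly exponential bound was conjectured in [BV, §1], and the conjecture is repeated in [BK] and [K, §1.3].

Likewise, a compact set defined by $s$ polynomials of degree $d$ in $\mathbb R^\ell$ has a triangulation of size $(sd)^{2^{O(\ell)}}$ [BPR]. Whether singly exponential size is always possible has been a long-standing question; see Basu–Karisani [BKa, §1.1].

### New results

Put
$$N_q(n,m)=6\left(d\,\mu\,(2q)^{\mu}\binom{m+n}{m}\right)^{k},\qquad \mu=\min(m,n).$$

**Theorem 1.** *In the spherical case, the fibres of a $\mathcal P$-closed set have at most $N_2(n,m)$ homotopy types. The fibres of an arbitrary $\mathcal P$-set have at most $N_{m(m+1)}(n,m)$ homotopy types.*

*In the affine case, the same bounds hold with $(n,m)$ replaced by $(\ell+1,m+1)$. For $m\le\ell$ they are at most*
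$$6\,d^k\,(33\ell/m)^{(m+1)k}\qquad\text{and}\qquad 6\,d^k\,(98m\ell)^{(m+1)k},$$
*respectively. All these bounds hold for semi-algebraic homotopy types over any real closed field.*

Thus both the word "stable" and the closedness hypothesis can be dropped from (1). The factors $2^{O(m^2k)}$ and $k^{O(mk)}$ disappear, and $d^{O(mk)}$ becomes $d^k$.

**Theorem 2.** *Let $m\ge2$, and suppose that $r=\lfloor n/(4m-4)\rfloor$ and $u=\lfloor n/(2k)\rfloor$ are positive. There is a spherical $\mathcal P$-closed family with $d=1$ whose fibres have at least*
$$\bigl(1+u\lfloor r^{m-1}/k\rfloor\bigr)^k$$
*different sequences of Betti numbers. The same holds for a family of subsets of $\mathbb R^n$ defined by $m$ quadratic equations.*

For fixed $m\ge2$, $k$ and $d$, the largest possible number of homotopy types, stable or ordinary, is therefore $\Theta(n^{mk})$ in the spherical case. In the affine case a gap remains: the number lies between $\Omega(\ell^{mk})$ and $O(\ell^{(m+1)k})$.

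**Theorem 3.** *Let $g\ge1$, $N=2^{2^g}$ and $\ell\ge124g+12$. There are three polynomials in $\mathbb Z[Y_1,\dots,Y_\ell,T]$, of total degree two and with coefficients of absolute value at most $\ell$, whose common zero sets $V_t\subset\mathbb R^\ell$, $t\in\mathbb R$, have the following properties.*

1. *The sets $V_t$ have more than $N$ homeomorphism types.*
2. *The compact sets $K_t=\{(p,\zeta)\in V_0\times\mathbb R:|p|^2+\zeta^2=t\}$ have more than $N/2$ homeomorphism types.*
3. *Every simplicial complex homeomorphic to $K_\ell$ has at least $N$ vertices. Every Whitney stratification of $K_\ell$ has at least $N$ points in its zero-dimensional strata. Both statements also hold for the intersection of three quadrics in $\mathbb{RP}^\ell$ obtained by homogenizing the equations of $V_0$.*

So the conjecture of [BV] is false, and no algorithm can output triangulations of semi-algebraic sets in singly exponential time. The bounds $2^{2^{O(\ell)}}$ from cylindrical decomposition are optimal up to the constant in the top exponent. By Theorem 1, the same family $V_t$ has only $O(\ell^4)$ homotopy types.

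Throughout, we use semi-algebraic triangulation, Hardt triviality and the Tarski–Seidenberg principle in their standard forms [BPR].

## 2. The upper bound

As in [BV], we perturb finitely many fibres simultaneously and then count the components of the complement of a discriminant. Perturbing by generic positive definite forms, as in [K, Chapter 3], lets us use the classical discriminant of a system of quadrics. We quote three results.

- **(T)** [S, C] A continuous semi-algebraic function on a compact semi-algebraic set is affine on each simplex of some triangulation. The triangulation can be chosen so that finitely many given semi-algebraic subsets are unions of open simplices.
- **(D)** [GKZ, Chapter 13; N, §3] For $1\le j\le n$ there is a nonzero real polynomial $\Delta_j$ in the coefficients of $j$ quadratic forms in $n$ variables, homogeneous of degree $2^{j-1}\binom nj$ in each form. It vanishes exactly when the forms have a common zero in $\mathbb C^n\setminus\{0\}$ at which their gradients are linearly dependent.
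- **(W)** [W, Theorem 2] If $\Phi\in\mathbb R[X_1,\dots,X_k]$ has degree at most $D$, where $D\ge1$, then $\{\Phi\ne0\}$ has at most $6(2D)^k$ connected components.

### 2.1. Moving the thresholds away from zero

**Lemma 4.** *Let $M$ be compact and semi-algebraic, let $\rho:M\to[0,\infty)$ be continuous and semi-algebraic, and put $Z=\rho^{-1}(0)$. Let $c$ be a map from $M$ to a finite set, with semi-algebraic fibres, whose restriction to $Z$ is locally constant. For all small $\varepsilon>0$:*

*(i) $Z$ is a deformation retract of both $\{\rho\le\varepsilon\}$ and $U=\{\rho<\varepsilon\}$.*

*(ii) If $c'$ is locally constant on $U$ and agrees with $c$ on $Z$ and outside $U$, then $c^{-1}(\Sigma)\simeq c'^{-1}(\Sigma)$ for every set $\Sigma$ of values.*

*Proof.* Apply (T) to $\rho$ and the fibres of $c$. Choose $0<\varepsilon<\eta$, with $\eta$ below every positive value of $\rho$ at a vertex. Put $O=\{\rho\le\eta\}$.

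Every simplex meeting $O$ has a vertex in $Z$. Keeping only the barycentric coordinates at vertices in $Z$, and renormalizing, defines a retraction $\pi:O\to Z$. For $y\in O\setminus Z$ and $0\le\tau\le\eta$, put
$$y_\tau=\pi(y)+\frac{\tau}{\rho(y)}\bigl(y-\pi(y)\bigr).$$
Then $\rho(y_\tau)=\tau$ and $\pi(y_\tau)=\pi(y)$. For $\tau>0$, the point $y_\tau$ lies in the same open simplex as $y$. Moving along these segments proves (i), and shows that $c'=c\circ\pi$ on $U$.

Let $A=c^{-1}(\Sigma)$ and $A'=c'^{-1}(\Sigma)$. The sets $O^+=\pi^{-1}(A\cap Z)$ and $O^-=O\setminus O^+$ are disjoint and compact. Put $A''=A\cup(U\cap O^+)$, so that $A'=A''\setminus(U\cap O^-)$.

The set $A''\cap O^-$ misses $Z$. Moving each $y\in A''\cap U\cap O^-$ to $y_\varepsilon$ is therefore a deformation retraction of $A''$ onto $A'$.

Next let $\varphi$ vanish on $[0,\varepsilon]$ and be affine on $[\varepsilon,\eta]$, with $\varphi(\eta)=\eta$. Move each $y\in O^+\setminus Z$ along its segment to $y_{\varphi(\rho(y))}$, and fix all other points. This homotopy preserves both $A$ and $A''$, and its final map sends $A''$ into $A$. Hence $A\simeq A''\simeq A'$. ∎

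The notation $1\gg\varepsilon_1\gg\dots\gg\varepsilon_m>0$ means that each real number $\varepsilon_p$ is small enough in terms of its predecessors. Finitely many requirements of this kind can be met simultaneously. The nonvanishing of a given nonzero polynomial in $\varepsilon=(\varepsilon_1,\dots,\varepsilon_m)$ is one such requirement.

The next lemma is a variant of a construction of Gabrielov and Vorobjov [GV].

**Lemma 5.** *Let $\psi$ be a Boolean formula in the signs of $f_1,\dots,f_m$, and put*
$$\Theta=\{\pm\varepsilon_p:1\le p\le m\}\cup\{\pm(\varepsilon_i-\varepsilon_p):1\le i<p\le m\}.$$
*There is a Boolean formula $\psi'$ in the signs of the $f_i-\theta$, $\theta\in\Theta$, depending only on $\psi$, with the following property. For any continuous semi-algebraic functions $f_i$ on a compact semi-algebraic set, and for $1\gg\varepsilon_1\gg\dots\gg\varepsilon_m>0$, the formulas $\psi$ and $\psi'$ define homotopy equivalent sets.*

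*If $\psi$ is a closed formula, one can take $\Theta=\{\pm\varepsilon_1\}$.*

*Proof.* Suppose first that $\psi$ is closed. Replace the atoms $f_i\ge0$ and $f_i\le0$ by $\max(-f_i,0)$ and $\max(f_i,0)$. Replace $\wedge$ by $\max$ and $\vee$ by $\min$. The zero set of the resulting function $\rho$ is the set defined by $\psi$. The set $\{\rho\le\varepsilon_1\}$ is defined by relaxing the atoms to $f_i\ge-\varepsilon_1$ and $f_i\le\varepsilon_1$. Now apply Lemma 4(i).

In general, let $h_1\ge\dots\ge h_m$ be the numbers $|f_i|$ in decreasing order. These are continuous semi-algebraic functions. Put
$$\rho_p=\max(h_p,\ \varepsilon_1-h_1,\dots,\varepsilon_{p-1}-h_{p-1}),\qquad Z_p=\{\rho_p=0\},\qquad U_p=\{\rho_p<\varepsilon_p\}.$$
Let $\sigma_p$ be the sign vector of $f$, with the $i$-th entry replaced by zero whenever $|f_i|<\varepsilon_p$.

We may assume $\varepsilon_p<\varepsilon_{p-1}/2$ for $p\ge2$. Then at each point of $U_p$, exactly $p-1$ of the $|f_i|$ exceed $\varepsilon_p$, and the others are less than $\varepsilon_p$. Thus $\sigma_p$ is locally constant on $U_p$ and equals $\operatorname{sign}f$ on $Z_p$.

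Define $c_0=\operatorname{sign}f$. Let $c_p$ equal $\sigma_p$ on $U_p$ and $c_{p-1}$ elsewhere. For $i<p$ we have $h_i\ge\varepsilon_i$ on $Z_p$, so $Z_p$ misses $U_i$. Hence $c_{p-1}=c_0=\sigma_p$ on $Z_p$. Lemma 4(ii) gives $c_{p-1}^{-1}(\Sigma)\simeq c_p^{-1}(\Sigma)$ for every set $\Sigma$ of sign vectors.

It remains to see that $c_m$ is determined, by a fixed rule, by the signs of the $f_i-\theta$. These signs determine each $\sigma_p$ and membership in each $U_p$. If $h_p<\varepsilon_p$ at a point, and $p$ is least with this property, then the point lies in $U_p$. So outside $\bigcup_pU_p$ we have $h_m\ge\varepsilon_m$, and there $c_m=c_0=\sigma_m$. ∎

### 2.2. Proof of Theorem 1

**The spherical case.** Let $\mathcal X\subset\mathbb R^k$ be a finite set of parameters whose fibres are pairwise not homotopy equivalent. Take $\Theta$ from Lemma 5 and put $q=|\Theta|$, so that $q=2$ or $q=m(m+1)$.

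Tuples of positive definite forms are Zariski dense among all tuples of quadratic forms. We can therefore choose positive definite forms $G_1,\dots,G_m$ such that $\Delta_{|J|}((G_i)_{i\in J})\ne0$ for all $J\subset\{1,\dots,m\}$ with $1\le|J|\le\mu$. Define
$$\Phi(x,\varepsilon)=\prod_{1\le|J|\le\mu}\ \prod_{\theta\in\Theta^J}\Delta_{|J|}\bigl((P_i(\cdot,x)-\theta_iG_i)_{i\in J}\bigr).$$

Fix $x$. By (D), the part of highest degree in $\varepsilon$ of each factor is $\Delta_{|J|}((G_i)_{i\in J})$ times a product of powers of the nonzero linear forms $-\theta_i$. So $\Phi(x,\cdot)$ is not the zero polynomial.

We can thus fix one $\varepsilon$ such that, for every $x\in\mathcal X$, we have $\Phi(x,\varepsilon)\ne0$ and Lemma 5 applies to the functions $f_i=P_i(\cdot,x)/G_i$ on $\mathbb S^{n-1}$. This gives a set $S'$, defined by the signs of the $P_i-\theta G_i$, with $S'_x\simeq S_x$ for all $x\in\mathcal X$.

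Suppose $\Phi(x,\varepsilon)\ne0$, and let $y\in\mathbb S^{n-1}$. For each $i$, at most one of the forms $P_i(\cdot,x)-\theta G_i$ vanishes at $y$. By Euler's identity, the gradients of the vanishing forms are orthogonal to $y$. If $n$ of them vanished, their gradients would be dependent, contradicting (D). So fewer than $n$ vanish, and by (D) their differentials are independent on $T_y\mathbb S^{n-1}$.

Along any smooth path in $\{\Phi(\cdot,\varepsilon)\ne0\}$, the velocity therefore lifts locally to a vector field tangent to all the hypersurfaces $P_i=\theta G_i$. A partition of unity gives a global lift. Since the sphere is compact, its flow gives a diffeomorphism preserving all the signs.

Hence the homeomorphism type of $S'_x$ is constant on each component of $\{\Phi(\cdot,\varepsilon)\ne0\}$. Distinct points of $\mathcal X$ must lie in distinct components. By (D) and Vandermonde's identity,
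$$\deg_x\Phi\le d\sum_{j=1}^{\mu}\binom mj q^j\,j\,2^{j-1}\binom nj\le\frac12\,d\,\mu\,(2q)^\mu\binom{m+n}{m}.$$
Now (W) gives $|\mathcal X|\le N_q(n,m)$.

**The affine case.** Let $\mathcal X$ be as before. By Hardt triviality for the function $|y|$, there is $R>0$ such that $S_x\cap\{|y|\le R\}\simeq S_x$ for all $x\in\mathcal X$. Replace each $P_i$ by $Y_0^2P_i(Y/Y_0,X)$, and add the condition $R^2Y_0^2-\sum_{i=1}^{\ell}Y_i^2\ge0$.

The fibres of the resulting spherical family consist of two disjoint copies of $S_x\cap\{|y|\le R\}$. For semi-algebraic sets, $A\sqcup A\simeq A'\sqcup A'$ implies $A\simeq A'$, as one sees by counting the components of each homotopy type. So the spherical bound applies with $\ell+1$ variables and $m+1$ forms.

For $m\le\ell$, the simplified bounds follow from
$$\binom{\ell+m+2}{m+1}\le(2e\ell/m)^{m+1},\qquad m+1\le(3/2)^{m+1},\qquad (m+1)(m+2)\le6m^2.$$

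**Real closed fields.** Fix the formula, and consider the universal family parametrized by the coefficients of the $m$ quadratic polynomials. Apply Hardt triviality and triangulation over the real algebraic numbers. The coefficient space splits into finitely many pieces, over each of which the fibres are semi-algebraically homotopy equivalent to a fixed finite simplicial complex. This remains true over every real closed field.

Merge the pieces whose complexes are homotopy equivalent. By simplicial approximation, these equivalences and their homotopies can be taken piecewise linear over $\mathbb Q$, so they also hold over every real closed field.

The theorem now amounts to a bound on the number of merged pieces met by the image of a polynomial map of degree at most $d$ in $k$ variables. This is a first-order statement, and it transfers from $\mathbb R$. ∎

## 3. The lower bound for homotopy types

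We use a diagonal version of Agrachev's duality [A]. Cohomology has rational coefficients, and $H_c$ denotes cohomology with compact supports.

**Lemma 6.** *Let $\alpha_1,\dots,\alpha_n$ be affine functions on $\mathbb R^s$. Define quadratic forms $Q_0,\dots,Q_s$ by*
$$\sum_j\alpha_j(\omega)y_j^2=Q_0(y)+\sum_{i=1}^s\omega_iQ_i(y).$$
*Put $Z=\{y\in\mathbb S^{n-1}:Q_0\le0,\ Q_1=\dots=Q_s=0\}$. For $J\subset\{1,\dots,n\}$, let $C_J$ be the set of $\omega$ such that $\alpha_j(\omega)\le0$ exactly when $j\in J$. Then*
$$\widetilde H^i(Z)\cong\bigoplus_JH_c^{\,i+s+1-|J|}(C_J).$$

*Proof.* We compute in two ways the compactly supported cohomology of
$$B=\Bigl\{(\omega,y)\in\mathbb R^s\times\mathbb R^n:\sum_j\alpha_j(\omega)y_j^2\le0\Bigr\}.$$

The closed subset of $B$ where $Q_1=\dots=Q_s=0$ is $\mathbb R^s\times\widehat Z$, where $\widehat Z\subset\mathbb R^n$ is the cone over $Z$. Over any other $y$, the fibre of $B$ is a closed half-space with normal $(Q_1(y),\dots,Q_s(y))$. So the complement of that closed subset is a product with $[0,\infty)$, and its $H_c^*$ vanishes. Hence
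$$H_c^{i+s+1}(B)\cong H_c^{i+1}(\widehat Z)\cong\widetilde H^i(Z).$$

Let $B_J$ be the part of $B$ over $C_J$. Shrinking the coordinates $y_j$, $j\notin J$, deformation retracts $B_J$ onto $C_J\times\mathbb R^J$. The homotopy is proper, because those coordinates are bounded over each compact subset of $C_J\times\mathbb R^J$. Thus $H_c^*(B_J)\cong H_c^{*-|J|}(C_J)$. The group $\{\pm1\}^n$ of sign changes of $y$ acts on this space by the character $\sigma\mapsto\prod_{j\in J}\sigma_j$.

Filter $B$ by the closed sets $\bigcup_{|J|\ge p}B_J$. The successive differences are topological disjoint unions of the $B_J$ with $|J|=p$. Different sets $J$ give different characters, so all connecting maps in the associated long exact sequences vanish. Therefore $H_c^*(B)\cong\bigoplus_JH_c^*(B_J)$. ∎

**Proof of Theorem 2.** Put $s=m-1$ and $L(\omega)=\sum_{i=1}^sr^{i-1}\omega_i$. Apply Lemma 6 to the following functions:

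- the $2sr$ *grid functions* $\pm(\omega_i-c)$, for $1\le i\le s$ and $c\in\{0,\dots,r-1\}$;
- the $ku$ functions $t_{aj}-L(\omega)$, where $t_{aj}=x_a-j/u$, for $1\le a\le k$ and $0\le j<u$;
- $n-2sr-ku\ge0$ copies of the constant $1$.

This gives a family $Z_x$ defined by $m$ forms of degree at most one in $x$. Put $h(v)=\#\{(a,j):t_{aj}\le v\}$, with $h(-\infty)=0$.

The grid functions divide $\mathbb R^s$ into $(2r+1)^s$ cells, each a product of points and open intervals. On a cell $C$ of dimension $e$, exactly $sr+s-e$ grid functions are nonpositive. The nonempty sets $C_J$ are the pieces obtained by cutting the cells according to the value of $h(L(\omega))$.

On each $C$, the piece with $h(L(\omega))=h(\inf_CL)$ is an open cell of dimension $e$. Every other piece is a product with a half-open interval, so its $H_c^*$ vanishes. By Lemma 6, $C$ contributes exactly one dimension to $\widetilde H^*(Z_x)$, in degree $sr-1+h(\inf_CL)$.

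By uniqueness of base-$r$ expansions, each integer $v\in[0,r^s-1]$ equals $\inf_CL$ for exactly $2^s$ cells. The remaining cells have infimum $-\infty$. Therefore
$$\sum_i\widetilde b_i(Z_x)\,\tau^i=\tau^{sr-1}\Bigl((2r+1)^s-(2r)^s+2^s\sum_{v=0}^{r^s-1}\tau^{h(v)}\Bigr).$$
Since $h$ is nondecreasing, the Betti numbers determine $h(0),\dots,h(r^s-1)$.

Let $b=\lfloor r^s/k\rfloor$, and restrict to parameters with $x_a\in\frac1u\mathbb Z\cap[(a-1)b,ab]$. There are $(1+ub)^k$ of these. For them,
$$\lceil t_{aj}\rceil\in[(a-1)b,ab]\subset[0,r^s].$$
So the values of $h$ determine the sorted list of the $ku$ integers $\lceil t_{aj}\rceil$. The $a$-th block of $u$ consecutive entries of this list has sum $\sum_j\lceil x_a-j/u\rceil=ux_a$. Thus the Betti numbers determine $x$.

For the last assertion, consider the $m$ equations
$$Q_1=\dots=Q_s=0,\qquad \varepsilon|y|^2-Q_0=1$$
in $\mathbb R^n$. Radial projection identifies their solution set with
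$$\{y\in\mathbb S^{n-1}:Q_1=\dots=Q_s=0,\ Q_0<\varepsilon\}.$$
By Lemma 4(i), one small $\varepsilon$ makes this homotopy equivalent to $Z_x$ for all the finitely many chosen $x$. ∎

## 4. Doubly exponentially many homeomorphism types

The proof of Theorem 3 has two ingredients. First, Boolean operations and closures can extract $2^{2^g}$ points from an arrangement of $O(g)$ quadrics. Second, the whole arrangement can be encoded in the topology of an intersection of three quadrics.

### 4.1. Closures simulate projections

We adapt the function-doubling idea of Davenport and Heintz [DH]. Their quantifiers are replaced by closures, which homeomorphisms preserve.

Use coordinates $(\mathbf p_1,\dots,\mathbf p_g,\xi)$ on $\mathbb R^{4g+1}$, where $\mathbf p_j=(a_j,b_j,c_j,e_j)$. Define
$$
\begin{aligned}
H_j&=\{e_j=0\}&&(1\le j\le g),\\
I&=\{a_1^2-(b_1+2e_1)e_1=0,\quad b_1^2-(c_1+2e_1)e_1=0\},\\
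L_j&=\{a_je_{j+1}-a_{j+1}e_j=0,\quad c_je_{j+1}-b_{j+1}e_j=0\}&&(1\le j<g),\\
R_j&=\{a_je_{j+1}-b_{j+1}e_j=0,\quad c_je_{j+1}-c_{j+1}e_j=0\}&&(1\le j<g),\\
E&=\{a_g\cdot1-\xi e_g=0,\quad c_g=0\}.
\end{aligned}
$$
Let $\mathcal F$ be the list of the $5g$ displayed polynomials. Each is written in the form $l_1l_2-l_3l_4$ with affine functions $l_i$, where a linear polynomial $l$ is read as $l\cdot1-0\cdot0$.

Put $F_1(\xi)=\xi^2-2$ and $F_{j+1}=F_j\circ F_j$. Then $F_{g+1}$ has degree $N=2^{2^g}$, and $F_{g+1}(2\cos\vartheta)=2\cos N\vartheta$. So it has $N$ distinct roots, all in $(-2,2)$. Let
$$\Lambda=\{(0,\dots,0,\xi):F_{g+1}(\xi)=0\}.$$

**Lemma 7.** *Every homeomorphism of $\mathbb R^{4g+1}$ that maps the zero set of each member of $\mathcal F$ onto itself also maps $\Lambda$ onto itself.*

*Proof.* We obtain $\Lambda$ from these zero sets by Boolean operations and closures. Put
$$\mathbf v_j(\theta)=(\theta,F_j(\theta),F_{j+1}(\theta),1),\qquad O_j=\mathbb R^{4g+1}\setminus(H_j\cup\dots\cup H_g).$$
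Let $W_j$ be the set of points of $O_j$ satisfying
$$\mathbf p_1=\dots=\mathbf p_{j-1}=0,\qquad \mathbf p_j=e_j\mathbf v_j(a_j/e_j).$$
Then $W_1=I\cap O_1$. We claim that for $j<g$,
$$W_{j+1}=\overline{W_j\cap L_j}\ \cap\ \overline{W_j\cap R_j}\ \cap H_j\cap O_{j+1}.\tag{2}$$

We work in $O_{j+1}\cap\{\mathbf p_1=\dots=\mathbf p_{j-1}=0\}$ and write $\mathbf p_{j+1}/e_{j+1}=(a,b,c,1)$. There,
$$
\begin{aligned}
W_j\cap L_j&=\{e_j\ne0,\ \ \mathbf p_j=e_j\mathbf v_j(a),\ \ b=F_{j+1}(a)\},\\
W_j\cap R_j&=\{e_j\ne0,\ \ \mathbf p_j=e_j\mathbf v_j(b),\ \ c=F_{j+1}(b)\}.
\end{aligned}
$$
Taking closures within $O_{j+1}$ just removes the condition $e_j\ne0$. So the right side of (2) is given by $\mathbf p_j=0$, $b=F_{j+1}(a)$ and $c=F_{j+1}(b)=F_{j+2}(a)$. This proves (2).

Finally, $W_g\cap E$ consists of the $N$ punctured lines
$$\mathbf p_1=\dots=\mathbf p_{g-1}=0,\qquad \mathbf p_g=e_g\mathbf v_g(\xi),\qquad e_g\ne0,\qquad F_{g+1}(\xi)=0.$$
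Hence $\Lambda=\overline{W_g\cap E}\cap H_g$. ∎

### 4.2. Three quadrics encode an arrangement

Let $r\ge2$. Call a list $(\alpha_i,\gamma_i)_{i=1}^r$ of pairs of affine functions on $\mathbb R^D$ *admissible* if
$$(\alpha_1,\gamma_1)=(0,-1),\qquad d\gamma_i\notin\mathbb R\,d\alpha_i\quad\text{for }i\ge2.$$
Put $A_i=\{\gamma_i\le\alpha_i^2\}$. For $i\ge2$ the function $\gamma_i-\alpha_i^2$ is a submersion, so $\partial A_i=\{\gamma_i=\alpha_i^2\}$.

Fix $\nu\ge r$. Introduce the $\ell=D+3+3r+\nu$ variables
$$y\in\mathbb R^D,\quad w\in\mathbb R,\quad \lambda_0=(u,v)\in\mathbb R^2,\quad \lambda_i=(\lambda_{i0},\lambda_{i1},\lambda_{i2})\in\mathbb R^3\ \ (1\le i\le r),\quad s\in\mathbb R^\nu.$$
Set $\kappa_0=uv$ and $\beta_0=v+wu$. For $1\le i\le r$, set
$$\kappa_i=\lambda_{i1}^2-\lambda_{i0}\lambda_{i2},\qquad \beta_i=\lambda_{i0}+2\alpha_i(y)\lambda_{i1}+\gamma_i(y)\lambda_{i2}.$$
Let $V\subset\mathbb R^\ell$ be the common zero set of the three quadratic polynomials
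$$P_1=\sum_{i=0}^r\kappa_i,\qquad P_2=|s|^2+\sum_{i=0}^ri\,\kappa_i,\qquad P_3=\sum_{i=0}^r\beta_i.\tag{3}$$
We identify $\mathbb R^D$ with the subset $\{w=0,\ \lambda=0,\ s=0\}$ of $V$.

**Proposition 8.** *Let $V$ and $V'$ come from admissible lists with the same $D,r,\nu$. Every homeomorphism $V\to V'$ restricts to a homeomorphism of $\mathbb R^D$ that maps $A_i$ onto $A_i'$ for every $i$.*

*Proof.* For a space $M$, let $\operatorname{Sing}M$ be the closed set of points that have no open neighbourhood homeomorphic to a Euclidean space. Define subsets of $V$ by
$$B=\{\lambda=0,\ s=0\}\cong\mathbb R^{D+1},$$
$$\Sigma_i=\{\lambda_i\ne0,\ \ \lambda_j=0\text{ for }j\ne i,\ \ s=0,\ \ \kappa_i=\beta_i=0\}\qquad(0\le i\le r).$$
Put $\Sigma=B\cup\Sigma_0\cup\dots\cup\Sigma_r$. We show that each of these sets is determined by the topology of $V$.

*Step 1: $V\setminus\Sigma$ is smooth.* Suppose that $\sum_a\omega_a\,dP_a=0$ at a point of $V$, with $\omega\ne0$. The coefficients of $dw$ and $dv$ give
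$$\omega_3u=0,\qquad \omega_1u+\omega_3=0.$$
Multiplying the second equation by $\omega_3$ gives $\omega_3=0$. Each $\kappa_i$ is nondegenerate, so $(\omega_1+i\omega_2)\lambda_i=0$ for all $i$. Hence there is an index $i$ such that $\lambda_j=0$ for all $j\ne i$. Then $0=P_2-iP_1=|s|^2$, so the point lies in $\Sigma$.

*Step 2: the sets $\Sigma_i$.* On $\Sigma_0$, the equations $\kappa_0=\beta_0=0$ say that $u\ne0$ and $v=w=0$. There $d\kappa_0=u\,dv$ and $d\beta_0=dv+u\,dw$ are independent.

Let $i\ge1$. If $\lambda_{i2}=0$, then $\kappa_i=\beta_i=0$ forces $\lambda_i=0$. So near a point of $\Sigma_i$, the smooth cone $\kappa_i=0$ is parametrized by $\lambda_i=\tau(\sigma^2,\sigma,1)$ with $\tau\ne0$. On this cone,
$$\beta_i=\tau\bigl(\sigma^2+2\alpha_i(y)\sigma+\gamma_i(y)\bigr).$$
This function has nonzero differential at its zeros. For $i\ge2$ this is because $2\sigma\,d\alpha_i+d\gamma_i\ne0$. For $i=1$ it is because the zeros are $\sigma=\pm1$.

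Thus $d\kappa_i$ and $d\beta_i$ are independent along $\Sigma_i$, for every $i$. In particular $\Sigma_0$ is a manifold of dimension $D+1$, and the other $\Sigma_i$ are manifolds of dimension $D+2$.

The quadratic polynomial in $\sigma$ has a real root exactly when $y$ lies in the closed set $A_i$. Letting $\lambda_i\to0$, we get
$$\overline{\Sigma_0}\cap B=\mathbb R^D,\qquad \overline{\Sigma_i}\cap\mathbb R^D=A_i\quad(i\ge1).\tag{4}$$
Also, $\overline{\Sigma_1}$ is the product of $B$ with the union of the two lines $\mathbb R(1,\pm1,1)$.

*Step 3: the local topology along $\Sigma_i$.* Let $p\in\Sigma_i$. By Step 2, the functions $P_1$, $P_3$, the coordinates of $s$, and the coordinates of the $\lambda_j$ with $j\ne i$ have independent differentials at $p$. They therefore form part of a local coordinate system. The remaining equation of $V$ can be written
$$P_2-iP_1=|s|^2+\sum_{j\ne i}(j-i)\kappa_j=0.$$
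This is a nondegenerate quadratic form in $s$ and the $\lambda_j$ with $j\ne i$. The form $\kappa_0$ has signature $(1,1)$, and the other $\kappa_j$ have signature $(2,1)$. So this form has signature $(n_i^+,n_i^-)$, where
$$n_i^+=\nu+2r-i,\qquad n_0^-=r,\qquad n_i^-=r+i-1\quad(i\ge1).$$
Since $\nu\ge r\ge2$, we have $n_i^+>n_i^-\ge2$.

Near $p$, the space $V$ is therefore the product of $\mathbb R^{\dim\Sigma_i}$ with the cone over $\mathbb S^{n_i^+-1}\times\mathbb S^{n_i^--1}$. This product has dimension $\ell-3$. The local homology $H_*(V,V\setminus\{p\})$ is nonzero in exactly the three degrees
$$\ell-2-n_i^+\ <\ \ell-2-n_i^-\ <\ \ell-3.$$
So $p\in\operatorname{Sing}V$, and the lowest of these degrees determines $i$. Since $B\subset\overline{\Sigma_1}$, Step 1 now gives $\operatorname{Sing}V=\Sigma$.

*Step 4: $\operatorname{Sing}\Sigma=B$.* Each $\Sigma_i$ is a manifold and is open in $\Sigma$, so $\operatorname{Sing}\Sigma\subset B$. The set $\Sigma$ has dimension $D+2$. It contains $\overline{\Sigma_1}$, which is a union of two linear spaces of dimension $D+2$ meeting along $B$.

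If $\Sigma$ were a manifold near a point of $B$, it would have dimension $D+2$ there. By invariance of domain, the first linear space would then contain a neighbourhood of that point in $\Sigma$. This is impossible, because every such neighbourhood contains points of the second space outside $B$.

*Conclusion.* A homeomorphism $V\to V'$ maps $\Sigma$ onto $\Sigma'$ by Step 3, and $B$ onto $B'$ by Step 4. It preserves local homology, so it maps each $\Sigma_i$ onto $\Sigma_i'$. Now apply (4). ∎

### 4.3. Proof of Theorem 3

**Construction.** For each polynomial $l_1l_2-l_3l_4$ in $\mathcal F$, add four new coordinates $z_1,\dots,z_4$ to $\mathbb R^{4g+1}$. This gives $\mathbb R^D$ with $D=24g+1$.

Form a list starting with $(0,-1)$. For each member of $\mathcal F$, append the five pairs
$$(l_1+l_2,\,z_1),\quad(l_1-l_2,\,z_2),\quad(l_3+l_4,\,z_3),\quad(l_3-l_4,\,z_4),\quad(0,\ z_1-z_2-z_3+z_4).\tag{5}$$
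End the list with $(0,\ \xi-t)$. The list is admissible and has length $r=25g+2$.

Since $\ell\ge124g+12=D+3+4r$, the number $\nu=\ell-D-3-3r$ is at least $r$. Let $V_t$ be defined by (3). The parameter occurs only in the term $-t\lambda_{r2}$ of $P_3$. The three polynomials have total degree two, and their coefficients are integers of absolute value at most $r<\ell$.

**Part 1.** Let $\phi:V_t\to V_{t'}$ be a homeomorphism. By Proposition 8, it restricts to a homeomorphism of $\mathbb R^D$ that preserves $\partial A_i$ for $2\le i<r$ and maps $\{\xi\le t\}$ onto $\{\xi\le t'\}$.

Intersect the boundaries belonging to the first four pairs in (5), over all members of $\mathcal F$. The result is the graph $\Gamma$ of a polynomial map, given by $z_1=(l_1+l_2)^2$ and so on. We identify $\Gamma$ with $\mathbb R^{4g+1}$. On $\Gamma$,
$$z_1-z_2-z_3+z_4=4(l_1l_2-l_3l_4).$$
Thus $\phi$ restricts to a homeomorphism of $\Gamma$ that preserves the zero set of each member of $\mathcal F$. By Lemma 7,
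$$\phi(\Lambda)=\Lambda.\tag{6}$$
It follows that $\Lambda\cap\{\xi\le t\}$ and $\Lambda\cap\{\xi\le t'\}$ have the same cardinality. As $t$ varies, this cardinality takes all the values $0,1,\dots,N$. This proves Part 1.

**Essential points.** Call a point of a space *essential* if none of its open neighbourhoods is homeomorphic to a product $W\times\mathbb R$. This property is local and topologically invariant.

In a finite simplicial complex, every essential point is a vertex. In a closed Whitney stratified set, every essential point lies in a zero-dimensional stratum, by the Thom–Mather theorem on local topological triviality along strata [M].

We claim that every $p\in\Lambda$ is essential in $V_0$. Otherwise, write a neighbourhood of $p$ as $W\times\mathbb R$, with $p=(x_0,0)$. The space $W$ is locally compact and metrizable. Choose a compactly supported continuous function $\chi:W\to[0,1]$ with $\chi(x_0)=1$. For $0<c<1$, the map
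$$(x,\tau)\longmapsto\bigl(x,\ \tau+c\,\chi(x)\max(0,1-|\tau|)\bigr)$$
extends by the identity to a homeomorphism of $V_0$. These homeomorphisms send $p$ to infinitely many different points. This contradicts (6), because $\Lambda$ is finite.

We also need the positions of these points. At a point of $\Lambda\subset\Gamma$, exactly $2g+4$ of the added coordinates are identically $1$, two equal $\xi^2$, and the rest vanish. So its norm in $\mathbb R^\ell$ satisfies
$$|p|^2=2g+4+\xi^2+2\xi^4<2g+40<\ell.\tag{7}$$
In particular, the points of $\Lambda$ have at least $N/2$ different norms.

**Part 3.** The open subset $\{\zeta\ne0\}$ of $K_t$ consists of two copies of $V_0\cap\{|p|^2<t\}$. By (7), $K_\ell$ has at least $2N$ essential points. The projective intersection of three quadrics contains $V_0$ as an open subset, so it has at least $N$ essential points. This proves Part 3.

**Part 2.** By Hardt's theorem, for all but finitely many $t$ the function $|p|^2$ on $V_0$ is trivial over some interval $(t-\delta^2,t+\delta^2)$. For such $t$,
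$$K_t\cap\{|\zeta|<\delta\}\cong\bigl(V_0\cap\{|p|^2=t\}\bigr)\times(-\delta,\delta).$$
So $K_t$ has no essential point with $\zeta=0$, and its number of essential points is
$$2\,\#\{p\in V_0:\ p\text{ is essential and }|p|^2<t\}.$$
This number is finite because $K_t$ is compact and triangulable. It is nondecreasing in $t$, and it increases strictly when $t$ crosses any of the values in (7). Hence it takes more than $N/2$ values. This proves Part 2. ∎
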